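# Products of exactly two primes in almost all very short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matomäki proved that almost all intervals $(x-h\log X,x]$, $x\in(X/2,X]$, contain a product of *at most* two primes once $h\to\infty$. We prove that they contain products of *exactly* two primes once $h\ge(\log\log X)^{2+\varepsilon}$. The best previous interval length for this conclusion was $(\log X)^{2.1}$. Our exponent $1$ of $\log X$ is optimal.

## 1. Introduction

Call $n$ a $P_k$ number if $\Omega(n)\le k$, and an $E_k$ number if $\Omega(n)=k$. The letters $p,q,r$ denote primes.

### Known results

Matomäki [M] proved that, for $2\le h\le X^{1/100}$, the interval $(x-h\log X,x]$ contains $\gg h$ numbers of type $P_2$ for all $x\in(X/2,X]$ outside a set of measure $O(X/h)$. The prime factors of these numbers exceed $X^{1/8}$. Pandey [Pa] obtained an analogue for arithmetic progressions.

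Because of the parity barrier, this method cannot produce $E_2$ numbers. These were found in almost all intervals of length $(\log X)^c$ with $c=7+\varepsilon$ by Harman [H], $c=3.51$ by Teräväinen [Te], and $c=2.1$ by Matomäki and Teräväinen [MT]. The last is, to my knowledge, the current record. For the easier case of $E_3$ numbers, [Te] obtained the length $\log X(\log\log X)^{6+\varepsilon}$.

### New results

**Theorem 1.** Let $X$ be large and $H=h\log X$. Let $\mathcal N(x)$ count the $E_2$ numbers in $(x-H,x]$.

(a) Fix $0<\varepsilon\le1$. Suppose $X\ge X_0(\varepsilon)$ and $(\log\log X)^{2+\varepsilon}\le h\le X^{1/100}$, and put $h_0=\min(h,\log X)$. Then
$$\mathcal N(x)\ge \frac{\varepsilon}{50}\,h\log h_0$$
for all $x\in(X/2,X]$ outside a set of measure $O_\varepsilon(Xh_0^{-\varepsilon/12})$.

(b) If $2\le h\le\exp((\log X)^{1/6})$, then $\mathcal N(x)\ge h/4$ for all $x\in(X/2,X]$ outside a set of measure $O\big(X\log H\sqrt{(\log h)/h}\big)$.

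For $h\ge(\log\log X)^{2+\varepsilon}$, part (a) replaces $\Omega(n)\le2$ in Matomäki's theorem by $\Omega(n)=2$, and increases the count by an unbounded factor. For $h\ge(\log X)^\delta$ the count is $\gg_\delta h\log\log X$, which matches the average order for both $E_2$ and $P_2$ numbers. Since these numbers have density $\sim\log\log X/\log X$, our interval length is optimal up to a factor $(\log\log X)^{3+\varepsilon}$.

Theorem 1 does not contain all of [M]. That paper also covers smaller $h$, and has larger prime factors and a smaller exceptional set.

We deduce Theorem 1 from an asymptotic formula. Put
$$S_P(x,H)=\sum_{P<p\le2P}\ \sum_{x-H<pr\le x}\log r,\qquad \sigma_P=\sum_{P<p\le2P}\frac1p .$$

**Theorem 2.** Let $X$ be large, $h\ge2$ and $H=h\log X$. Suppose that $H^{100}\le P\le\exp((\log X)^{1/5})$ and $\log P\le h$. Then
$$\frac1X\int_{X/3}^X\Big|\frac{S_P(x,H)}{\sigma_PH}-1\Big|^2dx\ll\eta,\qquad \eta:=\Big(\frac{(\log P)^3\log h}{h\log H}\Big)^{1/2}.$$

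We also improve the length $\sqrt x(\log x)^{1.55}$ obtained in [MT] for $E_3$ numbers in all intervals.

**Corollary 3.** For fixed $\varepsilon>0$ and all large $x$, there is an $E_3$ number in $(x-\sqrt x\log x\,(\log\log x)^{1+\varepsilon},x]$.

### Method

In [MT] the small prime factor is smaller than $H$. We take it much larger than $H$. After Cauchy–Schwarz and a change of variable, the problem becomes that of bounding the norm of a matrix indexed by the primes in $(P,2P]$. Its $(p,q)$ entry records whether $y/(pq)$ is very close to a sifted integer. We bound this norm on average over $y$ by the trace method.

The ideas of dilating by primes, and of studying divisibility graphs through high traces, come from work on Chowla's conjecture by Tao [Ta], Helfgott–Radziwiłł [HR] and Pilatte [Pi], and from the dilation graphs of [O]. No result of those papers is used. The splitting of frequencies in Section 6 follows Matomäki–Radziwiłł [MR].

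## 2. Quoted results

Implied constants are absolute unless indicated. We use the prime number theorem, the standard upper bound sieve, the mean value theorem
$$\int_{-T}^T\Big|\sum_{n\le U}a_nn^{-it}\Big|^2dt\ll(T+U)\sum_n|a_n|^2,$$
and the following three facts.

**(A) The fundamental lemma.** Let $\kappa\ge1$, $z\ge2$ and $s\ge10\kappa$. For each prime $r<z$ remove $\omega(r)\le\kappa$ residue classes, and put $\delta=\prod_{r<z}(1-\omega(r)/r)$. The number of remaining integers in an interval of length $U$ is
$$\delta U\big(1+O(e^{c_1\kappa-s})\big)+O\big(z^s(c_1\log z)^\kappa\big),$$
where $c_1$ is absolute.

This is trivial if $\delta=0$. Otherwise it follows from [FI, Theorem 6.9]. That theorem gives the relative error $e^{9\kappa-s}K_0^{10}$ whenever $K_0>1$ and
$$\prod_{w\le r<z}(1-\omega(r)/r)^{-1}\le K_0(\log z/\log w)^\kappa\qquad(2\le w<z).$$
We may take $K_0=e^{O(\kappa)}$: the primes $r\le2\kappa$ contribute at most $\prod_{r\le2\kappa}r$, and Mertens' theorem handles the rest. The sieve remainder is $\ll z^s\prod_{r<z}(1+\kappa/r)$.

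**(B) Random matrices.** Let $A$ be a real symmetric $N\times N$ matrix whose entries on and above the diagonal are independent, centred and bounded by $1$ in absolute value. If $\max_i\sum_j\mathbb EA_{ij}^2\le v$ and $\ell\ge\max(1,\log N)$, then the operator norm satisfies
$$(\mathbb E\|A\|^\ell)^{1/\ell}\ll\sqrt v+\sqrt\ell .$$

For symmetrically distributed entries, this follows by integrating the bound $\mathbb P(\|A\|\ge3\sqrt v+t)\le Ne^{-ct^2}$ of [BvH, Corollary 3.12]. In general, subtract an independent copy and use Jensen's inequality.

**(C) Zeros of $\zeta$** [I, Theorems 6.1 and 11.1]. For large $T$, every zero with $|\Im\rho|\le T$ satisfies the Vinogradov–Korobov bound
$$1-\Re\rho\gg(\log T)^{-2/3}(\log\log T)^{-1/3}.$$
For $3/4\le\sigma\le1$, Huxley's estimate bounds the number of these zeros with $\Re\rho\ge\sigma$ by $O\big(T^{3(1-\sigma)/(3\sigma-1)}(\log T)^{44}\big)$.

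## 3. A weighted inequality

In Sections 3–6 we assume the hypotheses of Theorem 2. Let $\mathcal P$ be the set of primes in $(P,2P]$, and let $\ell$ be the least even integer with $\ell\ge\log P$. Put
$$L=\log X,\qquad N=|\mathcal P|,\qquad K=\frac P{100H},\qquad Y=12XP.$$
Both $h$ and $K$ are large, and
$$100\log H\le\ell\ll L^{1/5},\quad \ell\le2h,\quad N\le e^\ell,\quad \frac KN\asymp\frac\ell H,\quad P^\ell=X^{o(1)},\quad \eta^2\ge\frac{\ell^2}h. \tag{1}$$

**The sieve.** Put $s=3\ell\log h$ and $z=X^{1/(2s)}$. Then $10\ell\le s\le\ell^2$, so $P^4<z<X^{1/20}$. Let $\mathcal R$ be the set of primes in $(P^4,z)$. For $m\in\mathbb Z$, define:

- $\alpha(m)=1$ if $m$ is divisible by no prime $r\le\sqrt H$ and by no prime of $\mathcal P$, and $\alpha(m)=0$ otherwise;
- $\beta(m)=1$ if $m$ is divisible by no prime of $\mathcal R$, and $\beta(m)=0$ otherwise.

Let $\mathcal J=\{j\in\mathbb Z:|j|\le400HP+1\}$ and $W=|\mathcal J|$. Put
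$$\pi_r=\frac1{r-W+1},\qquad V=\prod_{r\in\mathcal R}(1-\pi_r),\qquad \Delta=\frac{hs}{\log H}.$$
By Mertens' theorem and (1),
$$0<V\le1,\qquad V\ll\ell s/L,\qquad \ell\le\Delta\le h^3. \tag{2}$$

**The weights.** Let $\phi(t)=\max(1-|t|,0)$. For a function $a$ on $\mathbb Z$, write
$$\mu_a(u)=K\sum_{m\in\mathbb Z}a(m)\,\phi(K(u-m)).$$
At most one term of this sum is nonzero. Set $\psi_1=\mu_1-1$ and $\psi_2=\mu_{\alpha(\beta-V)}$. Both are bounded by $K$ in absolute value. Since $\alpha\beta\le V+\alpha(\beta-V)$,
$$\mu_{\alpha\beta}\le V+V\psi_1+\psi_2. \tag{3}$$

For functions on $(0,\infty)$, write $\|F\|_2^2=\int_0^\infty|F(x)|^2dx/x$. Call a bounded measurable real function $F$ *admissible* if it is supported in $[X/20,6X]$ and $\|F\|_\infty\le P^2\|F\|_2$. Put
$$G(u)=\frac1N\sum_{p\in\mathcal P}F(pu). \tag{4}$$

**Proposition 4.** If $F$ is admissible, then
$$L\int_0^\infty\mu_{\alpha\beta}(u)G(u)^2\frac{du}u\ll L\|G\|_2^2+\eta\|F\|_2^2 .$$

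For a bounded real function $\psi$, let $A_\psi(y)$ be the symmetric $\mathcal P\times\mathcal P$ matrix with zero diagonal and entries $\psi(y/(pq))$ for $p\ne q$. Put
$$[\psi]=\Big(\frac1Y\int_0^Y\operatorname{tr}A_\psi(y)^\ell\,dy\Big)^{1/\ell}.$$

**Lemma 5.** If $F$ is admissible, then
$$\Big|\int_0^\infty\psi(u)G(u)^2\frac{du}u\Big|\ll\frac{\|\psi\|_\infty+[\psi]}N\,\|F\|_2^2 .$$

*Proof.* Expand $G^2$ as a sum over $p,q\in\mathcal P$. The terms with $p=q$ contribute at most $\|\psi\|_\infty\|F\|_2^2/N$. In each other term substitute $y=pqu$. These terms sum to
$$\frac1{N^2}\int_0^\infty\sum_{p\ne q}\psi\Big(\frac y{pq}\Big)F\Big(\frac yq\Big)F\Big(\frac yp\Big)\frac{dy}y .$$
The absolute value of this is at most $N^{-1}\int\|A_\psi(y)\|Z(y)\,dy/y$, where $Z(y)=N^{-1}\sum_pF(y/p)^2$.

The function $Z$ is supported in $[Y/240,Y]$, is bounded by $P^4\|F\|_2^2$, and satisfies $\int Z\,dy/y=\|F\|_2^2$. Also $\|A_\psi\|^\ell\le\operatorname{tr}A_\psi^\ell$, since $\ell$ is even. Hölder's inequality for the measure $Z\,dy/y$ gives
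$$\int\|A_\psi(y)\|Z(y)\frac{dy}y\le(240P^4)^{1/\ell}[\psi]\,\|F\|_2^2\ll[\psi]\,\|F\|_2^2.\qquad\square$$

The next two sections prove the following bounds.

**Lemma 6.** $[\psi_1]\ll\sqrt{KN\ell}+K\ell$.

**Lemma 7.** $[\psi_2]\ll K\sqrt\Delta$.

*Proof of Proposition 4.* Insert (3) and apply Lemma 5 to $\psi_1$ and $\psi_2$. The constant $V$ contributes at most $L\|G\|_2^2$. By (1), (2) and Lemmas 6 and 7, the coefficients of $\|F\|_2^2$ are bounded as follows:
$$\frac{LK}N\ll\frac\ell h\le\eta,\qquad \frac{L[\psi_2]}N\ll\frac\ell h\sqrt\Delta\ll\eta,$$
$$\frac{LV[\psi_1]}N\ll\ell s\Big(\frac\ell{\sqrt H}+\frac{\ell^2}H\Big)\ll\frac{\ell^3\log h}{\sqrt{hL}}\ll\eta\Big(\frac{\ell^5}L\Big)^{1/2}\ll\eta.\qquad\square$$

## 4. Proof of Lemma 6

By Poisson summation,
$$\psi_1(u)=\sum_{a\ne0}c(a)e^{2\pi iau},\qquad c(a)=\Big(\frac{\sin(\pi a/K)}{\pi a/K}\Big)^2\le\min\Big(1,\frac{K^2}{a^2}\Big).$$
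All sums over $a$ below omit $a=0$. For $p\in\mathcal P$ and any residue $b$ modulo $p$,
$$\sum_ac(a)\ll K,\qquad \sum_{a\equiv b\ (p)}c(a)\ll1,\qquad \sum_{q\in\mathcal P}\ \sum_{a\equiv bq\ (p)}c(a)\ll K. \tag{5}$$
The first two bounds are immediate, since $1\le K\le P$. For the third, if $b\not\equiv0$ then the classes $bq$ are distinct, and the first bound applies. If $b\equiv0$, the sum is $\ll NK^2/P^2\le K$.

A *closed walk* is a sequence $p_1,\dots,p_\ell,p_{\ell+1}=p_1$ in $\mathcal P$ with $p_i\ne p_{i+1}$ for all $i$. The trace of $A_{\psi_1}(y)^\ell$ is the sum, over closed walks, of $\prod_i\psi_1(y/(p_ip_{i+1}))$.

Each such product is bounded by $K^\ell$ and has period $p_1\cdots p_\ell$. Replacing its average on $[0,Y]$ by its average over a period therefore costs $O((2PNK)^\ell/Y)=O(1)$ in total. Hence
$$[\psi_1]^\ell=\sum_{\text{closed walks}}\ \sum_{a_1,\dots,a_\ell}c(a_1)\cdots c(a_\ell)+O(1),\tag{6}$$
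where the inner sum is restricted by
$$\sum_{j=1}^\ell\frac{a_j}{p_jp_{j+1}}=0. \tag{7}$$

Call step $i\in\{1,\dots,\ell\}$ *fresh* if $p_{i+1}\notin\{p_1,\dots,p_i\}$, and *closing* if $p_i\notin\{p_{i+1},\dots,p_{\ell+1}\}$. Each prime of the walk other than $p_1$ accounts for exactly one fresh step and one closing step, and $p_1$ accounts for neither. So the numbers of fresh and closing steps are equal.

If step $i$ is closing, no term of (7) with $j>i$ involves $p_i$. Multiplying (7) by $p_i$ and reducing modulo $p_i$ gives
$$a_i\equiv b_i\,p_{i+1}\pmod{p_i},\qquad b_i=-p_i\sum_{j<i}\frac{a_j}{p_jp_{j+1}}. \tag{8}$$
The rational number $b_i$ is $p_i$-integral, and depends only on $p_1,\dots,p_i$ and $a_1,\dots,a_{i-1}$.

Fix $p_1$, and fix which steps are fresh and which are closing. There are at most $4^\ell N$ possibilities. Now choose the pairs $(a_i,p_{i+1})$ in order. At a step that is not fresh there are at most $\ell$ choices of $p_{i+1}$. By (5) and (8), the sum of $c(a_i)$ over the allowed pairs satisfies the following bounds, uniformly in the earlier choices.

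| Step | Bound |
|---|---|
| fresh and closing | $O(K)$ |
| neither | $O(K\ell)$ |
| fresh only | $O(KN)$ |
| closing only | $O(\ell)$ |

The last two types occur equally often. Thus the sum in (6) is at most $N\cdot O(K\ell+\sqrt{KN\ell})^\ell$. Since $N^{1/\ell}\le e$, the lemma follows. $\square$

## 5. Proof of Lemma 7

Define the matrices
$$B=K^{-1}A_{\mu_\alpha}(y),\qquad C=K^{-1}A_{\psi_2}(y),\qquad C^+=C+2VB .$$
Write $y=n+\tau$ with $n\in\mathbb Z$ and $0\le\tau<1$. Since $pq/K\le400HP$, for $p\neq q$ we have
$$B_{pq}=\sum_{\substack{j\in\mathcal J\\ pq\mid n+j}}\alpha\Big(\frac{n+j}{pq}\Big)\,\phi\Big(\frac{K(\tau-j)}{pq}\Big).$$
At most one term is nonzero, so $0\le B_{pq}\le1$. If $B_{pq}=0$, then $C_{pq}=C_{pq}^+=0$. Otherwise, call the index $j_{pq}$ of the nonzero term the *label* of $\{p,q\}$. Then
$$C_{pq}=B_{pq}\big(\beta(n+j_{pq})-V\big),\qquad C^+_{pq}=B_{pq}\big(\beta(n+j_{pq})+V\big).$$
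By the definition of $\alpha$, the only primes of $\mathcal P$ dividing $n+j_{pq}$ are $p$ and $q$. Hence **distinct pairs have distinct labels**.

All three matrices are periodic in $y$, with period
$$\prod_{p\in\mathcal P}p^2\prod_{r\le\sqrt H}r\prod_{r\in\mathcal R}r.$$
Let $\mathbb E$ denote the average over this period. Under $\mathbb E$, the variable $\tau$ and the residues of $n$ modulo the displayed prime powers are independent and uniform. The matrix $B$ and the labels do not depend on the residues modulo the primes of $\mathcal R$.

We first estimate moments under $\mathbb E$, and then transfer them to $[0,Y]$.

**Step 1: degrees.** Let $D_p=\#\{q:B_{pq}\ne0\}$ and $D=\max_pD_p$. We claim that
$$\big(\mathbb E(VD)^\ell\big)^{1/\ell}\ll\Delta. \tag{9}$$

Fix $p$, and condition on $n$ modulo $p\prod_{r\le\sqrt H}r$. This determines the set $\mathcal J_p$ of those $j\in\mathcal J$ for which $n+j$ is divisible by $p$ and by no prime $r\le\sqrt H$. The quotients $(n+j)/p$ lie in an interval of length $O(H)$. The upper bound sieve therefore gives $|\mathcal J_p|\ll H/\log H$.

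If $B_{pq}\ne0$, then $q\mid n+j$ for some $j\in\mathcal J_p$. These divisibility events, for $q\ne p$, are conditionally independent. Their probabilities sum to at most
$$N|\mathcal J_p|/P\ll\lambda,\qquad \lambda:=\frac H{\ell\log H}.$$
It follows that $\mathbb Ee^{D_p}\le e^{O(\lambda)}$, and so $\mathbb Ee^D\le e^{\ell+O(\lambda)}$. Markov's inequality and integration of the tail give $(\mathbb ED^\ell)^{1/\ell}\ll\lambda+\ell\ll\lambda$. Finally $V\lambda\ll\Delta$ by (2), which proves (9).

**Step 2: comparison with independent entries.** Condition on $B$ and the labels. For $r\in\mathcal R$, let $\mathcal S_r=\{j\in\mathcal J:r\mid n+j\}$. These sets are independent. Since $r>W$, the set $\mathcal S_r$ equals any given singleton with probability $1/r$, and is otherwise empty.

Form sets $\mathcal S_r'$ by including each $j\in\mathcal J$ with probability $\pi_r$, independently over all $j$ and $r$. Conditional on $|\mathcal S_r'|\le1$, a given singleton has probability
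$$\frac{\pi_r}{1+(W-1)\pi_r}=\frac1r .$$
Thus $(\mathcal S_r)_r$ has the law of $(\mathcal S'_r)_r$ conditioned on the event that $|\mathcal S'_r|\le1$ for all $r$. This event fails with probability at most
$$W^2\sum_{r\in\mathcal R}\pi_r^2\ll H^2/P^2,$$
so it holds with probability at least $1/2$.

Let $\xi_j$ be the indicator that $j\notin\bigcup_r\mathcal S_r'$. The $\xi_j$ are independent and have mean $V$. Define $C'_{pq}=B_{pq}(\xi_{j_{pq}}-V)$ when $B_{pq}\neq0$, and $C'_{pq}=0$ otherwise. By the previous paragraph, the conditional expectation of $\|C\|^\ell$ is at most twice that of $\|C'\|^\ell$.

Since the labels are distinct, (B) applies to $C'$ with $v=VD$. Now remove the conditioning, and use (9) and $\ell\le\Delta$. As $\|B\|\le D$, we obtain
$$(\mathbb E\|C\|^\ell)^{1/\ell}\ll\sqrt\Delta,\qquad (\mathbb E\|C^+\|^\ell)^{1/\ell}\ll\Delta. \tag{10}$$

**Step 3: transfer.** We claim that
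$$\frac1Y\int_0^Y\operatorname{tr}C^\ell\,dy=\mathbb E\operatorname{tr}C^\ell+O\big(e^{c_1\ell-s}\,\mathbb E\operatorname{tr}(C^+)^\ell+1\big). \tag{11}$$

Fix a closed walk, and let $Q\le(2P)^{2\ell}$ be the product of the squares of its distinct primes. Write $y=y_0+Qk$ with $0\le y_0<Q$ and $k\in\mathbb Z$. Let $m_i(0)$ be a nearest integer to $y_0/(p_ip_{i+1})$, and put
$$m_i(k)=m_i(0)+\frac{kQ}{p_ip_{i+1}},\qquad \phi_i=\phi\Big(K\Big(\frac{y_0}{p_ip_{i+1}}-m_i(0)\Big)\Big).$$
The contribution of this walk to $\operatorname{tr}C^\ell$ is
$$\phi_1\cdots\phi_\ell\sum_{I\subseteq\{1,\dots,\ell\}}(-V)^{\ell-|I|}\chi_I(k),\qquad \chi_I(k)=\prod_{i=1}^\ell\alpha(m_i(k))\prod_{i\in I}\beta(m_i(k)).$$
Its contribution to $\operatorname{tr}(C^+)^\ell$ is the same expression with $V$ in place of $-V$.

Every prime of the walk divides $Q/(p_ip_{i+1})$, so whether it divides $m_i(k)$ does not depend on $k$. For any other prime $r$, the condition $r\mid m_i(k)$ defines one class of $k$ modulo $r$. Hence $\chi_I$ is either identically zero, or is the indicator that $k$ avoids at most $\ell$ classes modulo each prime $r<z$.

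Let $\delta_I$ be the mean of $\chi_I$ over a period. Apply (A) with $\kappa=\ell$. Since $z^s=X^{1/2}$ and $(c_1\log z)^\ell=X^{o(1)}$,
$$\sum_{k:\ 0\le y_0+Qk\le Y}\chi_I(k)=\delta_I\frac YQ\big(1+O(e^{c_1\ell-s})\big)+O(X^{2/3}).$$

Insert this into the contribution of the walk, integrate over $y_0$, divide by $Y$, and sum over all walks. The main terms give $\mathbb E\operatorname{tr}C^\ell$. Since $\phi_i\ge0$ and $\delta_I\ge0$, the relative errors give the first error term in (11). The remaining errors total $O((2N)^\ell(2P)^{2\ell}X^{2/3}/Y)=O(1)$. This proves (11).

Finally, the trace of an $N\times N$ matrix is at most $N$ times its norm, and $e^{-s/\ell}=h^{-3}$. So (10), (11) and (2) give
$$[\psi_2]/K\ll\sqrt\Delta+h^{-3}\Delta+1\ll\sqrt\Delta.\qquad\square$$

## 6. Proof of Theorem 2

### 6.1 Reduction

Let $\vartheta(u)=\sum_{r\le u}\log r$ and $R(x)=\sum_{p\in\mathcal P}(\vartheta(x/p)-x/p)$. Then
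$$S_P(x,H)-\sigma_PH=R(x)-R(x-H).$$
We use the averaging device of Saffari and Vaughan [SV]. Add and subtract $R(x-v)$, and average over $v\in[2H,3H]$. This gives
$$\int_{X/3}^X|R(x)-R(x-H)|^2dx\ll\frac1H\int_{X/4}^X\int_H^{3H}|R(x)-R(x-v)|^2\,dv\,dx.$$
Substitute $v=\theta x$. It then suffices to prove, uniformly for $H/X\le\theta\le12H/X$, that
$$\int_{X/4}^X|R(x)-R(x-\theta x)|^2dx\ll\eta X(\sigma_PH)^2. \tag{12}$$

Put $M=X/P$. Fix a smooth function $\Phi$ with values in $[0,1]$, supported in $[1/20,2]$ and equal to $1$ on $[1/10,1]$. Define
$$f(u)=\frac1{\theta M}\Bigg(\sum_{(1-\theta)u<r\le u}\Phi\Big(\frac rM\Big)\log r-\int_{(1-\theta)u}^u\Phi\Big(\frac vM\Big)dv\Bigg),\qquad F(x)=\frac1N\sum_{p\in\mathcal P}f\Big(\frac xp\Big).$$
Then $f$ is supported in $[M/20,3M]$, and $F$ is supported in $[X/20,6X]$. For $x\in[X/4,X]$ we have
$$F(x)=\frac{R(x)-R(x-\theta x)}{N\theta M},\qquad N\theta M\asymp\sigma_PH .$$
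So (12) will follow from
$$\|F\|_2^2\ll\eta. \tag{13}$$

Every prime $r$ counted in $f(u)$ exceeds $z$, and hence has $\alpha(r)=\beta(r)=1$. It also satisfies $K|u-r|\le3K\theta M<1/2$. Moreover $1/(\theta M)\le100K$. These facts and Chebyshev's bound give
$$|f(u)|\ll1+L\mu_{\alpha\beta}(u),\qquad \int_0^\infty|f(u)|\frac{du}u\ll1. \tag{14}$$

### 6.2 The exceptional frequencies

Write
$$\widehat f(t)=\int_0^\infty f(u)u^{-it}\frac{du}u,\qquad \Pi(t)=\frac1N\sum_{p\in\mathcal P}p^{-it},\qquad \mathcal T=\{t\in\mathbb R:|\Pi(t)|>1/H\}.$$

**Lemma 8.** $\displaystyle\int_{\mathcal T}|\widehat f(t)|^2dt\ll H^{-2}$.

*Proof.* Interchanging the order of summation and integration gives
$$\widehat f(t)=\frac{\Theta(t)}\theta\int_1^{1/(1-\theta)}w^{-it}\frac{dw}w,$$
where
$$\Theta(t)=\frac1M\Bigg(\sum_r\Phi\Big(\frac rM\Big)r^{-it}\log r-\int_0^\infty\Phi\Big(\frac vM\Big)v^{-it}dv\Bigg).$$
Thus $|\widehat f(t)|\ll|\Theta(t)|\min(1,1/(\theta|t|))$.

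Put $T=M^{11/10}$. For $U\ge T$ we have $\int_{U\le|t|\le2U}|\Theta|^2dt\ll UL/M$. This follows from the mean value theorem for the sum, and from partial integration for the integral. Summing dyadically,
$$\int_{|t|>T}|\widehat f|^2dt\ll\frac L{\theta^2MT}\ll LP^2M^{-1/10}\ll H^{-2}.$$

Next let $k=\lceil\log T/\log P\rceil$. The squares of the coefficients of $(\sum_{p\in\mathcal P}p^{-it})^k$ sum to at most $k!N^k$. Also $Pk/N\ll L$. The mean value theorem therefore gives
$$\operatorname{meas}(\mathcal T\cap[-T,T])\ll\Big(\frac{2PkH^2}N\Big)^k\le H^{4k}\le(TP)^{1/25}\le M^{1/10}. \tag{15}$$

Now let $|t|\le T$. We apply the smoothed explicit formula, that is, Mellin inversion followed by a shift of the contour to real part $-1/2$. The pole of $\zeta$ cancels the integral in $\Theta$, and higher prime powers contribute $O(M^{-1/2})$. Summing over the nontrivial zeros, we obtain
$$|\Theta(t)|\ll M^{-1/2}+\sum_\rho\frac{M^{\Re\rho-1}}{(1+|\Im\rho-t|)^3}.$$

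Let $\mathcal Z$ be the multiset of zeros with $\Re\rho\ge9/10$ and $|\Im\rho|\le2T$. There are $O(\log(2+|v|))$ zeros with ordinate in $[v,v+1]$, so the zeros outside $\mathcal Z$ contribute $O(LM^{-1/10})$. By Cauchy–Schwarz,
$$|\Theta(t)|^2\ll L^2M^{-1/5}+L\sum_{\rho\in\mathcal Z}\frac{M^{2\Re\rho-2}}{(1+|\Im\rho-t|)^3}.$$
Together with (15), this yields
$$\int_{\mathcal T\cap[-T,T]}|\widehat f|^2dt\ll L^2M^{-1/10}+L\sum_{\rho\in\mathcal Z}M^{2\Re\rho-2}.$$

For $\sigma\ge9/10$, (C) shows that $\mathcal Z$ has $\ll M^{(33/17)(1-\sigma)}L^{44}$ members with $\Re\rho\ge\sigma$. Split $\Re\rho$ into ranges of length $1/L$, and use $33/17<2$ together with the zero-free region. The last term is then
$$\ll L^{46}\exp\big(-cL^{1/3}(\log L)^{-1/3}\big)$$
for some $c>0$. This is $O(H^{-2})$, because $\log H\le L^{1/5}$. $\square$

### 6.3 Proof of (13)

We may assume that $\|F\|_2^2\ge\eta\ge h^{-1/2}$. By (14), $\|F\|_\infty\ll LK\le P$. Hence $F$ is admissible. Define $G$ by (4). A change of variable gives
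$$\|F\|_2^2=\int_0^\infty f(u)G(u)\frac{du}u.$$
By Cauchy–Schwarz, (14) and Proposition 4,
$$\|F\|_2^4\le\int|f|\frac{du}u\int|f|\,G^2\frac{du}u\ll L\|G\|_2^2+\eta\|F\|_2^2 .$$

We have $\widehat F=\Pi\widehat f$, $\widehat G=\overline\Pi\widehat F$ and $|\Pi|\le1$. So Plancherel's theorem and Lemma 8 give
$$\|G\|_2^2\le H^{-2}\|F\|_2^2+\int_{\mathcal T}|\widehat f|^2dt\ll H^{-2}\big(\|F\|_2^2+1\big).$$
Since $LH^{-2}\le1/h\le\min(\eta,\eta^2)$, we conclude that
$$\|F\|_2^4\ll\eta\|F\|_2^2+\eta^2.$$
This proves (13), and with it Theorem 2. $\square$

## 7. Proofs of Theorem 1 and Corollary 3

**Theorem 1(a).** Write $L=\log X$. Put $k=\lfloor h/h_0\rfloor$, $h'=h/k$ and $H'=h'L$. Then $h_0\le h'\le2h_0$ and $H'\le2L^2$. Let $P$ run over the powers of $2$ with
$$L^{300}\le P\le\exp\big(h_0^{\varepsilon/20}\log L\big).$$
Since $(\log L)^2\le h_0^{2/(2+\varepsilon)}\le h_0^{1-\varepsilon/3}$, each pair $(h',P)$ satisfies the hypotheses of Theorem 2, with
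$$\eta^2\ll h_0^{3\varepsilon/20-\varepsilon/3}\log h_0\ll_\varepsilon h_0^{-\varepsilon/6}.$$
Set
$$S(x)=\sum_P\sum_{i=0}^{k-1}S_P(x-iH',H'),\qquad \sigma=\sum_P\sigma_P=\frac\varepsilon{20}\log h_0+O(1).$$

The quantity $S(x)/(\sigma H)-1$ is a convex combination of the quantities $S_P(x-iH',H')/(\sigma_PH')-1$. For $x\in(X/2,X]$, all the points $x-iH'$ lie in $[X/3,X]$. Theorem 2 and convexity give
$$\int_{X/2}^X\Big|\frac{S(x)}{\sigma H}-1\Big|^2dx\ll_\varepsilon Xh_0^{-\varepsilon/12}.$$
Hence $S(x)\ge\sigma H/2$ outside a set of the stated measure.

In each product $pr$ counted by $S(x)$ we have $p=X^{o(1)}<r$. So each $E_2$ number in $(x-H,x]$ is counted at most once, with weight at most $L$. Outside the exceptional set it follows that
$$\mathcal N(x)\ge\frac{\sigma h}2\ge\frac\varepsilon{50}h\log h_0.\qquad\square$$

**Theorem 1(b).** If $h<200\log H$, the permitted exceptional measure is $\gg X$ and there is nothing to prove. Otherwise repeat the argument above with $k=1$, letting $P$ run over the powers of $2$ in $[H^{100},H^{200}]$. Now $\sigma=\log2+o(1)>1/2$ and $\eta\ll\log H\sqrt{(\log h)/h}$. $\square$

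**Corollary 3.** We may assume $\varepsilon\le1$. Put
$$w=\sqrt x\log x\,(\log\log x)^{1+\varepsilon},\qquad U=\frac{x\log x}w,\qquad X=\frac xU,\qquad H=\frac{c'w}U,$$
where $0<c'\le1/3$ is a small constant. Then $H\asymp\log X(\log\log X)^{2+2\varepsilon}$, so Theorem 1(a) applies.

By the upper bound sieve, the number of pairs of distinct primes in $(U,3U/2]$ at distance at most $c\log U$ is
$$\ll\frac U{\log^2U}\sum_{j\le c\log U}\frac j{\varphi(j)}\ll\frac{cU}{\log U}.$$
For a small fixed $c>0$, we can therefore choose $\gg U/\log U$ primes $r\in(U,3U/2]$ that are mutually at least $c\log U$ apart. The corresponding points $x/r$ are $\gg w/U$ apart.

If $c'$ is small enough, the intervals $[x/r-H,x/r]$ are thus disjoint subsets of $(X/2,X]$. Their total measure is $\gg HU/\log U\gg X$. So one of them contains a point outside the exceptional set of Theorem 1(a). For that $r$ there is an $E_2$ number $n\in(x/r-2H,x/r]$. Then $nr$ is an $E_3$ number in $(x-w,x]$. $\square$
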